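\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\df}{\mathbf d}
\newcommand{\ef}{\mathbf e}
\newcommand{\tf}{\mathbf t}
\newcommand{\de}{\boldsymbol\delta}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Vol}{\operatorname{Vol}}

\title{High genus asymptotics for Gromov--Witten invariants on toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
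We determine the exponential growth rate of the number of curves on the toric surface of an $h$-transverse polygon when the genus is proportional to the perimeter, for every value of the ratio. We also prove that the genus $g$ logarithmic Gromov--Witten potential grows like $(2g)!\,A^{-2g}$ at every positive point of the domain of convergence of the genus zero potential. The number $A$ is a period of a Landau--Ginzburg potential built from rational curves. For the projective plane we express it through the quantum differential equation, and hence through Kontsevich's numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The growth of curve counts on a surface has been studied at two extremes. At fixed cogenus the counts are polynomials in the curve class. This is G\"ottsche's conjecture \cite{Go}, proved in \cite{Tz,KST}, with toric versions due to Fomin--Mikhalkin and Ardila--Block \cite{FM,AB}. Ding--Ni \cite{DN} added a Lambda class and deduced the asymptotics along dilations of an $h$-transverse polygon. At fixed genus the growth is factorial. Its form for $\mathbb P^2$ was predicted by Di Francesco--Itzykson \cite{DI} and established by Tian--Wei and Guo--Tian--Xu \cite{TW,GTX}. The latter authors point out that their results give no estimate uniform in the genus.

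The range in which the genus is proportional to the degree governs the divergence of the genus expansion. String theory predicts that a genus $g$ potential grows like $(2g)!\,A^{-2g}$ \cite{Sh}, and that the instanton action $A$ is a period of the mirror \cite{DMP}. We prove this prediction, and find the asymptotics in that range, for the toric surfaces considered in \cite{DN}. They include the plane, the Hirzebruch surfaces, the smooth toric del Pezzo surfaces and many singular surfaces.

\subsection*{Main results}
Fix an $h$-transverse lattice polygon with a horizontal bottom edge. Its right and left edges have directions $(r,-1)$ and $(l,-1)$ with $r,l\in\mathbb Z$, and it may have a horizontal top edge. A \emph{degree} $\df$ assigns nonnegative integer lengths to all these edges so that they close up to a polygon $\Delta(\df)$. Write $|\df|$ for the sum of the lengths.

Let $N_{g,\df}$ be the number of irreducible genus $g$ curves with Newton polygon $\Delta(\df)$ through $|\df|+g-1$ general points of $(\C^*)^2$. It is the logarithmic Gromov--Witten invariant with simple free contacts. Attach a positive variable $x_r,x_l,x_t,x_b$ to each right, left, top and bottom edge, with $x_t=0$ if there is no top edge. Put
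\[
V_{g,\df}=\frac{N_{g,\df}}{(|\df|+g-1)!},\qquad F_g(x)=\sum_\df V_{g,\df}\,x^\df .
\]
Let $\U$ be the interior of the set of positive $x$ at which $F_0$ converges.

Put $\Pi(\xi)=\sum_{l,r}x_lx_re^{(r-l)\xi}$. Define $a=\sum_{k\ne0}a_k(z)e^{k\xi}$, $b=\sum_{k\neq0}b_k(z)e^{k\xi}$ and $\rho=\sum_k\rho_k(z)e^{k\xi}$, as power series in $x$, by $\rho=\Pi e^b$ and, for $k>0$,
\begin{equation}\label{trees}
\begin{aligned}
a_k(z)&=x_t\delta_{k1}+k\int_0^z\rho_k,&\qquad b_k(z)&=k\int_0^za_k,\\
a_{-k}(z)&=x_b\delta_{k1}+k\int_z^1\rho_{-k},& b_{-k}(z)&=k\int_z^1a_{-k}.
\end{aligned}
\end{equation}
These series count genus zero floor diagrams. For $x\in\U$ they converge on a simply connected open subset $\D$ of $[0,1]\times\R$. The function
\[
W=a+e^y+\rho e^{-y}
\]
is a deformation of the Hori--Vafa potential, written in mutated coordinates. The one-form
\begin{equation}\label{omega}
\omega^\lambda=\frac{\sqrt2}{\pi}\int_\R(\lambda-W)_+^{1/2}\,(d\xi+e^y\,dz)\,dy
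\end{equation}
on $\D$ is closed. Let $P(\lambda,x)$ be its integral from $(z,\xi)=(1,-\infty)$ to $(0,+\infty)$, and put
\[
A(x)=\max_{\lambda>0}P(\lambda,x).
\]
Section \ref{s2} justifies these definitions and shows that $0<A(x)<\infty$.

\begin{theorem}[Theorem \ref{potential}]\label{i1}
For $x\in\U$ all the series $F_g(x)$ converge, and
\[
\lim_{g\to\infty}\Bigl(\frac{F_g(x)}{(2g)!}\Bigr)^{1/2g}=\frac1{A(x)}.
\]
\end{theorem}

\begin{theorem}[Theorem \ref{counts}]\label{i2}
Let $n\to\infty$, $g/n\to\vartheta\in[0,\infty)$ and $\df/n\to\de$, where $\de$ has positive entries. Then
\[
N_{g,\df}=(|\df|+g-1)!\,(2g)!\,e^{n\Phi(\vartheta,\de)+o(n)},\qquad
\Phi(\vartheta,\de)=\inf_{x\in\U}\bigl(-\de\cdot\log x-2\vartheta\log A(x)\bigr).
\]
\end{theorem}

The same formula holds with a fixed Lambda class inserted (Corollary \ref{lambda}).

For the plane there is one essential variable $x$, and $\U$ becomes an interval $(0,x_c)$. Let $\theta=x\partial_x$ and $F=\sum_dN_{0,d}\,x^dT^{3d-1}/(3d-1)!$.

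\begin{theorem}[Theorem \ref{plane}]\label{i3}
For $s>0$ there is a unique real analytic function $I(s;x,T)$ on $\{x>0,\ T\ge0,\ xT^3<x_c\}$ with
\begin{equation}\label{qde}
\theta^2I+s\,\partial_TI+s\,(\theta^3F)\,\theta I-s^2(\theta^2\partial_TF)\,I=0,\qquad
I|_{T=0}=\int_{\R_{>0}^2}e^{-s(X+Y+\frac x{XY})}\frac{dX\,dY}{XY}.
\end{equation}
The period $P$ of $\mathbb P^2$ is determined by $\int_0^\infty e^{-s\lambda}P(\lambda,x)\,d\lambda=I(s;x,1)/\sqrt{2\pi s^3}$.
\end{theorem}

The proof splits a floor diagram into a core, which carries the genus, and trees. The trees solve the dispersionless Toda equation. Over a short time the core is governed by one eigenvalue of a transfer operator, which we compute from the equilibrium of a Calogero--Moser system. What remains is a variational problem for the total weight of the core, and the closed form $\omega^\lambda$ solves it.

\subsection*{Relation with previous results}
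Asymptotics with genus proportional to size were obtained for triangulations by Budzinski--Louf \cite{BL}, for disconnected Hurwitz numbers in \cite{CLW}, and for maps satisfying linear recurrences in \cite{EFLW}. Borot--Eynard--Giacchetto \cite{BEG} proved upper bounds of order $C^g(2g)!$ for topological recursion. For compact Calabi--Yau threefolds the instanton action has been studied numerically \cite{CSV}. We know of no earlier determination of the rate in Theorem \ref{i2} for $\vartheta>0$. Our results are logarithmic: we do not determine the factor $e^{o(n)}$.

Several ingredients come from elsewhere. The decomposition into core and trees is classical \cite{Wr}. The transfer operator is that of Cooper--Pandharipande \cite{CP}. A Hamilton--Jacobi description of rational curves relative to a divisor appears in \cite{EGH}. The continuum limit in Proposition \ref{eigen} is of the kind studied in \cite{HSV}. Our $W$ is a floor diagram counterpart of Gross's potential \cite{Gr}, and the proof of Theorem \ref{i3} uses Barannikov's normalization argument \cite{Ba}.

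\subsection*{Organization of the paper}
Section \ref{s2} studies the trees and the period. Section \ref{s3} studies the transfer operator. Section \ref{s4} proves matching upper and lower bounds and derives the main theorems.

\subsection*{AI disclosure}
This paper was written by an AI system.

\section{Floor diagrams, rooted trees and periods}\label{s2}

The letters $c,C$ denote positive constants that may change from line to line. Subscripts $z,\xi,\lambda,\mu,\rho$ denote partial derivatives, and a dot denotes $d/dz$.

\subsection{Floor diagrams}

\begin{definition}
A \emph{diagram} consists of the following data.
\begin{enumerate}
\item Finitely many \emph{floors} $v$, each with a time $z_v\in(0,1)$, a left direction $l$ and a right direction $r$.
\item \emph{Edges}, each running from a floor to a later floor, with weights $w_e\in\mathbb Z_{>0}$. There are also \emph{legs} of weight one: top legs run from time $0$ to a floor, and bottom legs from a floor to time $1$. At each floor the outgoing weight minus the incoming weight equals $r-l$.
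\item For each edge and leg a \emph{mark}, which is a time in the interval that it spans.
\end{enumerate}
Floors and marks are called \emph{events}, and their times are distinct. The degree $\df$ counts the directions and the legs. \emph{Volume} means Lebesgue measure on the times of the events, multiplied by $x^\df\prod_ew_e^2$.
\end{definition}

Remembering only the order of the events gives a marked floor diagram. By the theorem of Brugall\'e--Mikhalkin \cite{BM}, if $\Delta(\df)$ is two-dimensional then $N_{g,\df}$ is the sum of $\prod w_e^2$ over the connected marked floor diagrams of degree $\df$ and first Betti number $g$. These have $|\df|+g-1$ events, so their total volume is $V_{g,\df}x^\df$. Segments affect only finitely many terms of $F_0$, and we take this volume as the definition of $V_{g,\df}$ for them.

Either top legs are allowed or some $r-l$ is positive. So for $k\in\{1,-1,-2\}$ we can fix a floor with legs whose outgoing edges must carry $k$ more weight than its incoming edges. We call it a \emph{$k$-floor}.

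\begin{lemma}\label{glue}
There are degrees $\ef,\ef'$ such that the following statements hold.
\begin{enumerate}
\item If $\df$ has positive entries, then $V_{0,\df}>0$.
\item For each $\eps>0$ there is $c>0$ such that, for all $(g_i,\df_i)_{1\le i\le p}$,
\[
V_{\sum g_i,\ \sum\df_i+(p-1)\ef}\ \ge\ \prod_i c\,e^{-\eps(|\df_i|+g_i)}V_{g_i,\df_i}.
\]
\item For each $p\geq1$ there is $c_p>0$ with $V_{ph,h\ef'}\ge c_p^h(2ph)!$ for all $h\ge p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a path with one floor for each row of $\Delta(\df)$, weighted by the interior widths of the polygon.

(2) Compress the $p$ diagrams linearly into $[\sigma,1-\sigma]$, with $\sigma$ small. To join two consecutive diagrams, add two $1$-floors and one $(-2)$-floor. From each $1$-floor run a path of weight one through the first floor of one of the two diagrams to the $(-2)$-floor. Put all new events outside $[\sigma,1-\sigma]$. No cycle is created, and the sequence of diagrams can be recovered up to reversal.

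(3) Put $2h$ $1$-floors followed by $2h$ $(-1)$-floors in $[1/3,2/3]$. Join floors $i$ and $i+1$ by $p+1$ edges if $h<i\le2h$, and by one edge otherwise. The sum of $\prod w_e^2$ is at least $h!^2(2h-1)!^2(ch^{3p+2})^h$. There are fewer than $(8+p)h$ floors and edge marks, and the marks of the legs can be chosen freely outside $[1/3,2/3]$. This gives $V_{ph,h\ef'}\geq c^hh^{2ph}$.
\end{proof}

\subsection{Rooted trees}
A \emph{rooted tree} is a connected diagram of genus zero with a distinguished floor, at which the balancing condition is dropped. Its \emph{excess} is $r-l$ plus the incoming weight minus the outgoing weight at the root.

Decomposing at the root shows that $\rho_k(z)$ is the volume of the trees of excess $k$ rooted at time $z$. Likewise $b_k(z)$ and $b_{-k}(z)$ are the volumes of the branches of weight $k$ that enter and leave a floor at time $z$. Equations \eqref{trees} give
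\begin{equation}\label{toda}
b_z=a_\xi,\qquad a_z=\rho_\xi .
\end{equation}
Write $a_\pm,b_\pm$ for the parts with $\pm k>0$. The reflection $(z,\xi)\mapsto(1-z,-\xi)$ exchanges their roles. Every argument below has a reflected version, which we use freely.

We need two inequalities. The excess is at most a constant plus the incoming weight, so
\begin{equation}\label{excess}
\sum_{k>0}k\rho_ke^{k\xi}\le\rho\,(C+\partial_\xi b_+).
\end{equation}
If $\dot\zeta\le-v<0$ and $\phi_k(z)$ is a nonnegative constant multiple of $e^{k\zeta(z)}$, then \eqref{trees} gives
\begin{equation}\label{lyap}
\frac d{dz}\sum_{k>0}(a_k+vb_k)\phi_k\le\sum_{k>0}k(\rho_k-v^2b_k)\phi_k .
\end{equation}

\begin{lemma}
The set $\U$ is nonempty.
\end{lemma}

\begin{proof}
Solve \eqref{trees} by iteration, starting from $b=0$. The iterates increase coefficientwise. Suppose that one of them has $b_+(z,1-z)\le1$ and $b_-(z,-z)\le1$. On these two lines $\rho\le e^2\Pi$, which is small for small $x$. By \eqref{excess} and \eqref{lyap} with $v=1$, the next iterate satisfies the same bounds. Hence $F_0\le\int_0^1\rho_0<\infty$.
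\end{proof}

From now on $x\in\U$. Let $\xi_+(z)$ and $\xi_-(z)$ be the abscissae of convergence of $a_+$ and $a_-$. Both are nonincreasing, with $\xi_+(0)=\infty$ and $\xi_-(1)=-\infty$. Put
\[
\D=\{(z,\xi)\in[0,1]\times\R:\ \xi_-(z)<\xi<\xi_+(z)\}.
\]

\begin{lemma}\label{domain}
\begin{enumerate}
\item For $0<z<z'\le1$ we have $\liminf_k\frac1k\log b_k(z')\ge-\xi_+(z)>-\infty$. For $0\le z'<z<1$ we have $\liminf_k\frac1k\log b_{-k}(z')\ge\xi_-(z)>-\infty$.
\item We have $\xi_-(z)<\xi_+(z)$ for all $z$.
\item The set $\D$ is open in $[0,1]\times\R$. The functions $a,b,\rho$ are smooth on it, and on compact subsets they depend analytically on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $z'<1$. Put $z''=(z+z')/2$. Form a path of $p$ $1$-floors in $[z'',z']$ and let a branch of weight $j\ge2$ enter each of the first $p'$ of them. The edges of the path contribute at least $p!^2$, and its events at least $c^p/(2p)!$. Thus
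\[
b_{p+jp'}(z')\ge c^p\,b_j(z'')^{p'},
\]
with $c$ independent of $j$. Since $b_j(z'')\ge c\,a_j(z)$, taking $0\leq p-p'\le j$ gives $\liminf\frac1k\log b_k(z')\ge\frac1{j+1}\log(c\,a_j(z))$. Now take the upper limit in $j$. The case $p'=0$, with $b_k\le ka_k$, shows that $\xi_+<\infty$ at positive times.

(2) Choose $\sigma<1$ with $x/\sigma\in\U$, and let $z_1\le z_2+(1-\sigma)/2$. Take a tree of excess $k$ rooted before $z_1$ and a tree of excess $-k$ rooted after $z_2$. Compress them into $[0,\sigma]$ and $[1-\sigma,1]$, and join the roots by an edge. This gives a rational diagram with a distinguished edge and $|\df|\ge ck$. Hence
\[
k^2\int_0^{z_1}\rho_k\int_{z_2}^1\rho_{-k}\le C\sum_{|\df|\ge ck}|\df|\,V_{0,\df}(x/\sigma)^\df\le Ce^{-c'k}.
\]
So all the $a_k$ are finite, and (1) gives $\xi_-(z)\le\xi_+(z)-c'$ for $0<z<1$. Taking $z_2=0$ or $z_1=1$ gives $\xi_-(0)<\infty$ and $\xi_+(1)>-\infty$.

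(3) Keep $b_-$ fixed and solve for $a_+,b_+$ by iteration. These \emph{approximants} are entire in $e^\xi$ and increase to $a_+,b_+$. With $\rho=\Pi e^b$ computed from the approximant, they satisfy $\dot a_k\le k\rho_k$, and therefore \eqref{excess} and \eqref{lyap}.

Let $(z_1,\xi)\in\D$ with $z_1<1$. Put $\zeta=\xi-v(z-z_1)$ for $0\le z-z_1\le v^{-2}$, with $v$ large. Along this segment $\frac d{dz}(a_++vb_+)\le Cv^2$ as long as $\rho\le v^2$. So $b_+$ and $\rho$ are bounded independently of $v$ and of the approximant, and $\rho\le v^2$ persists. It follows that $\xi_+$ is right-continuous. By reflection $\xi_-$ is left-continuous, so $\D$ is open.

Smoothness follows from \eqref{toda}. The series have positive coefficients and (2) holds on all of $\U$. By H\"older's inequality in $(\log x,\xi)$, they therefore converge near a given point of $\D$ for all nearby $x$.
\end{proof}

Put $u=a+2\sqrt\rho=\min_yW$. It is strictly convex in $\xi$, and \eqref{toda} gives $u_z=\sqrt\rho\,u_\xi$. It grows exponentially as $\xi\to\infty$ at $z=0$, and as $\xi\to-\infty$ at $z=1$.

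\begin{lemma}\label{escape}
Let $\eps>0$ and let $\zeta$ solve $\dot\zeta=-\sqrt\rho-\eps$ in $\D$ on $[z_0,z_1)$. If its limit $\zeta(z_1)$ exceeds $\xi_-(z_1)$, then $\zeta(z_1)<\xi_+(z_1)$.
\end{lemma}

\begin{proof}
Near the curve, $a_-,b_-$ and their $\xi$-derivatives are bounded, and $\rho\ge\Pi\ge c$. Along it,
\[
\dot u=-\eps u_\xi,\qquad u_\xi\ge\partial_\xi a_++\sqrt\rho\,\partial_\xi b_+-C(1+u).
\]
So $u$ is bounded, and since $u>0$ the functions $\partial_\xi a_+$ and $\partial_\xi b_+$ are integrable along the curve. By \eqref{toda}, $\rho$ has a limit $\rho^*$ at $z_1$. Put $v=\sqrt{\rho^*}+\eps/2$ and choose $z'<z_1$ with $\sqrt\rho+\eps/4\le v\le-\dot\zeta$ on $[z',z_1)$.

For $\eta>0$ put $\phi_k=e^{k(\zeta+\eta)}-e^{k\zeta}$, and let $X=\sum_{k>0}(a_k+vb_k)\phi_k$ for an approximant. Since $k\phi_k\ge0$ for every $k\in\mathbb Z$, inequality \eqref{lyap} gives
\[
\dot X\le\Bigl[\rho_\xi-v^2\partial_\xi b_+\Bigr]_\zeta^{\zeta+\eta}
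=\Bigl[(\rho-v^2)\partial_\xi b_++\rho\,\partial_\xi(\log\Pi+b_-)\Bigr]_\zeta^{\zeta+\eta}.
\]
Between $\zeta$ and $\zeta+\eta$ the function $\log\rho$ changes by $O(X+\eta)$. While $X+\eta$ is small we therefore have $\rho(z,\zeta+\eta)\le v^2$. As $\partial_\xi b_+$ increases with $\xi$, this gives
\[
\dot X\le C(X+\eta)\bigl(1+\partial_\xi b_+(z,\zeta)\bigr).
\]
Also $X(z')\to0$ as $\eta\to0$, uniformly in the approximant. For small $\eta$, Gronwall's inequality keeps $X$ small up to $z_1$. Hence $\xi_+(z_1)\ge\zeta(z_1)+\eta$.
\end{proof}

\begin{lemma}\label{gamma}
Each function $u(z,\cdot)$ attains its minimum at a point $\gamma(z)$ of the slice of $\D$. We have $\dot\gamma=-\sqrt\rho$, and the minimum $u_0$ is independent of $z$.
\end{lemma}

\begin{proof}
We have $(\partial_z-\sqrt\rho\,\partial_\xi)u_\xi=(\sqrt\rho)_\xi u_\xi$. So wherever $\gamma$ exists it is smooth, $\dot\gamma=-\sqrt\rho$, and $u$ is constant along it. By reflection it is enough to show that $u_\xi>0$ somewhere on each slice. This holds at $z=0$. Suppose that it first fails at $z_1>0$. Then $\gamma$ exists on some $[z',z_1)$ and $\lim_{z\uparrow z_1}\gamma\ge\xi_+(z_1)$.

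Start a solution of $\dot\zeta=-\sqrt\rho-\eps$ at time $z'$, slightly above $\gamma$. We have $(\sqrt\rho)_\xi=(u_\xi-a_\xi)/2$, $a_\xi\ge-C$ and $u_{\xi\xi}>0$. Hence, while $\zeta>\gamma$,
\[
\tfrac d{dz}u_\xi\le(u_\xi/2+C)\,u_\xi .
\]
If the starting point is close enough to $\gamma$, then $u_\xi\le1$ throughout, for every $\eps$. So $u$ drops by at most $\eps$, and for small $\eps$ the curve never meets $\gamma$. By Lemma \ref{escape} it reaches time $z_1$ below $\xi_+(z_1)$, which is a contradiction.
\end{proof}

In particular $\D$ is simply connected. A \emph{descending path} starts at a point above $\gamma$, follows $\dot\zeta=-\sqrt\rho-\eps$ until it meets $\gamma$, and then follows $\gamma$. By Lemma \ref{escape} it stays in $\D$ up to time $1$. Along it $u$ is nonincreasing, and $\rho\geq\Pi$ is bounded below independently of $\eps$.

\subsection{The period}
For $\rho>0$ let $\nu(y)=\frac{\sqrt2}\pi(\lambda-e^y-\rho e^{-y})_+^{1/2}$. Define $M$ and $\E$ by
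\begin{equation}\label{ME}
M(\lambda,\rho)=\int\nu\,dy,\qquad \E\bigl(M(\lambda,\rho),\rho\bigr)=\int e^y\nu\,dy .
\end{equation}
Write $\lambda=2\sqrt\rho\,(1+2\kappa)$ with $\kappa>0$, and substitute $\sinh(\frac y2-\frac14\log\rho)=\sqrt\kappa\sin\varphi$. With $Q=(1+\kappa\sin^2\varphi)^{1/2}$ and integrals over $|\varphi|\le\pi/2$, we get
\[
M_\lambda=\frac{\rho^{-1/4}}{\sqrt2\,\pi}\int Q^{-1}d\varphi,\qquad
\E_\mu=\sqrt\rho\,\Bigl(\frac{2\int Q\,d\varphi}{\int Q^{-1}d\varphi}-1\Bigr).
\]
Thus $M$ is locally Lipschitz, and $\E(\mu,\rho)$ is smooth on $\mu\ge0$ and strictly convex in $\mu$, with $\E(0,\rho)=0$ and $\E_\mu(0,\rho)=\sqrt\rho$.

On $\D$ we write $M$ for $M(\lambda-a,\rho)$, so that $\omega^\lambda=M\,d\xi+\E(M,\rho)\,dz$. This form vanishes where $u\ge\lambda$. For smooth $f$ decaying at $+\infty$, equation \eqref{toda} gives
\begin{equation}\label{closed}
\partial_\xi\int e^yf(W)\,dy-\partial_z\int f(W)\,dy=a_\xi\int\partial_yf(W)\,dy=0 .
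\end{equation}
By approximation, $\omega^\lambda=d\Omega^\lambda$. We normalize $\Omega^\lambda$ to vanish at $(1,-\infty)$, so it equals $P(\lambda)$ at $(0,\infty)$.

\begin{lemma}\label{period}
\begin{enumerate}
\item The function $P$ is $C^1$ in $(\lambda,x)$ where $\lambda>u_0$. It attains a positive maximum at some $\lambda>u_0$.
\item Each function $\Omega^\lambda(z,\cdot)$ is nondecreasing and takes every value in $(0,P(\lambda))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Integrate along $z=1$ up to $\gamma(1)$, backwards along $\gamma$, and then along $z=0$. This contour meets $\{u=\lambda\}$ in two points, which gives differentiability. The two slices contribute $O(\sqrt\lambda\log^2\lambda)$ as $\lambda\to\infty$. The curve $\gamma$ contributes $-\int(\E-\sqrt\rho M)\,dz\le-c\lambda^{3/2}$. So $P\to-\infty$.

For $\lambda\le u_0$ we have $P=0$. For $\lambda$ slightly larger, $\omega^\lambda$ is supported in a compact tube around $\gamma$, and $P=\int M(0,\xi)\,d\xi>0$.

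(2) Along a descending path $\dot\Omega\ge\E-(\sqrt\rho+\eps)M\ge-C\eps$. Start at $z=0$ with $\xi$ large and let $\eps\to0$. This gives $\sup\Omega^\lambda(z,\cdot)\ge P$. By reflection $\inf\Omega^\lambda(z,\cdot)\le0$.
\end{proof}

From now on $\lambda$ is a maximizer of $P$, and $\Omega=\Omega^\lambda$. The next statement produces the trajectory that the core follows in the lower bound.

\begin{proposition}\label{path}
There are $0<z_0<z_1<1$, a bounded smooth curve $\xi^*$ in $\D$ over $(z_0,z_1)$, and a bounded smooth function $\mu>0$ on that interval, such that:
\begin{enumerate}
\item $\dot\xi^*=-\E_\mu(\mu,\rho)$ and $\dot\mu=\E_\rho(\mu,\rho)\rho_\xi$;
\item $\mu\,(\xi_+(z_0)-\xi^*)\to0$ as $z\downarrow z_0$, and $\mu\,(\xi^*-\xi_-(z_1))\to0$ as $z\uparrow z_1$;
\item the number $S=\int_{z_0}^{z_1}(\mu\E_\mu-\E)\,dz$ satisfies $0<S\le A$.
\end{enumerate}
\end{proposition}

\begin{proof}
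The function $\Theta=\partial_\lambda\Omega^\lambda$ is continuous. It vanishes at $(1,-\infty)$, and at $(0,\infty)$ because $P_\lambda=0$. It is locally constant on $\{u>\lambda\}$, and
\[
d\Theta=M_\lambda\bigl(d\xi+\E_\mu(M,\rho)\,dz\bigr)\quad\text{on }\{u<\lambda\}.
\]
Along descending paths $\dot\Theta\ge-C\eps$. So $\sup\Theta(z,\cdot)$ is nondecreasing in $z$, and by reflection so is $\inf\Theta(z,\cdot)$.

It follows that $\sup\Theta$ vanishes on an interval $[0,z_0]$ and is positive on $(z_0,1]$, while $\inf\Theta$ is negative exactly on an interval $[0,z_1)$. Since $\Theta$ is nonconstant on each slice, $z_0<z_1$. Since $u>\lambda$ near a point $(0,\xi)$ with $\xi$ large, $z_0>0$. Similarly $z_1<1$.

For $z_0<z<z_1$ the function $\Theta(z,\cdot)$ has a unique zero $\xi^*(z)$, and it lies in $\{u<\lambda\}$. Put $\mu=M(z,\xi^*)$. The formula for $d\Theta$ gives the first equation in (1), and $M_z=\partial_\xi[\E(M,\rho)]$ gives the second. The curve $\xi^*$ decreases and lies between $\xi_-(z_1)$ and $\xi_+(z_0)$, so $\mu$ is bounded.

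Since $\inf\Theta(z_0,\cdot)<0$, the limit of $\xi^*$ at $z_0$ exceeds $\xi_-(z_0)$. If it is smaller than $\xi_+(z_0)$, it is an interior maximum of $\Theta(z_0,\cdot)$. Then $u\ge\lambda$ there and $\mu\to0$. This proves (2).

We claim that $\sup_{\xi>\gamma(z)}u(z,\xi)\ge\lambda$ for $z<z_0$. Otherwise $\dot\Theta\ge c>0$ along all descending paths starting at time $z$ with $\eps$ small, and then $\sup\Theta(z_0,\cdot)>0$. This proves the claim.

For $\lambda'<\lambda$ the open set $\{z<z_0,\ \xi>\gamma,\ u>\lambda'\}$ therefore meets each slice with $z<z_0$ in a nonempty interval ending at $\xi_+$. It is connected, so $\Omega^{\lambda'}=P(\lambda')$ on it. Letting $\lambda'\to\lambda$ gives $\Omega\le A$ for $z\le z_0$. Since $M$ is bounded for bounded $\xi$ and $\xi^*\le\xi_+(z_0)$, we obtain $\limsup_{z\downarrow z_0}\Omega(z,\xi^*)\le A$. By reflection $\liminf_{z\uparrow z_1}\Omega(z,\xi^*)\ge0$. Along the curve $-\dot\Omega=\mu\E_\mu-\E>0$, which proves (3).
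\end{proof}

\section{The transfer operator}\label{s3}

In this section $\rho$ and $\hbar$ are positive numbers. A \emph{slab} is a diagram on a time interval of length $\tau$, with the following changes. There are no legs, but edges may enter at the left end or leave at the right end of the interval. Such an \emph{end} is called marked if its mark lies in the past. Floors carry no directions, and at each floor the incoming and outgoing weights are equal and positive. The total weight at any time is the \emph{flux}. The volume has a factor $w_e$ for each mark, a factor $w_e$ for each edge that terminates at a floor, and a factor $\rho\hbar^{\mathrm{val}(v)-2}$ for each floor.

Record unmarked and marked ends of weight $k$ by variables $p_k$ and $q_k$. Following \cite{CP}, put
\[
H=\sum_kkq_k\partial_{p_k}+\frac\rho{\hbar^2}\,[Y^0]\Bigl(e^{\hbar\sum p_kY^k}e^{\hbar\sum kY^{-k}\partial_{q_k}}-1\Bigr).
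\]
For monomials $\alpha,\beta$, let $K_\tau(\alpha,\beta)$ be the coefficient of $\beta$ in $e^{\tau H}\alpha$. It is the volume of the slabs with labelled incoming ends $\alpha$ and unlabelled outgoing ends $\beta$. In flux $m\geq1$ the matrix of $H$ is nonnegative and irreducible. Let $E_m=E_m(\rho,\hbar)$ be its Perron eigenvalue, and put $E_0=0$.

\subsection{The largest eigenvalue}

\begin{proposition}\label{eigen}
If $\hbar\to0$ and $\hbar m\to\mu\ge0$, then $\hbar E_m\to\E(\mu,\rho)$, locally uniformly in $(\mu,\rho)$.
\end{proposition}

\begin{proof}
Let $U(y)=\sum_{w>0}we^{-wy}=1/(4\sinh^2\frac y2)$. On $y_1>\dots>y_m$ consider the strictly convex proper function
\[
\mathcal C(y)=\sum_i(\rho e^{y_i}+e^{-y_i})+\hbar^2\sum_{i<j}U(y_i-y_j),
\]
with minimizer $y^*$. We first show that $E_m=\sum e^{-y_i^*}$.

The components of a slab from $p_1^m$ to $q_1^m$ are floor diagrams of rectangles, or single marked edges. Curve counts are invariant under transposing a rectangle. So $K_t(p_1^m,q_1^m)/m!$ is also the volume of the possibly disconnected diagrams of rectangles on $[0,t]$ with $m$ floors, with a factor $\rho$ for each top leg and $\hbar^2$ for each edge. Single marked edges correspond to isolated floors. Placing the floors at times $ts_i$ gives
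\[
\frac{K_t(p_1^m,q_1^m)}{m!}=t^m\int_{0<s_1<\dots<s_m<1}\operatorname{CT}e^{tG(s,y)}\,ds .
\]
Here CT is the constant term in the variables $e^{y_i}$, and
\[
G=\sum_i\bigl(\rho s_ie^{y_i}+(1-s_i)e^{-y_i}\bigr)-\hbar^2\sum_{i<j}(s_j-s_i)U'(y_i-y_j)=\sum_ie^{-y_i}+\sum_is_i\partial_i\mathcal C .
\]
The coefficients of $G$ are positive. Evaluating at $y^*$ therefore gives $E_m\le\sum e^{-y_i^*}$.

For the converse we find an interior point $s$ with $\nabla_yG(s,y^*)=0$. With $s_0=0$ and $s_{m+1}=1$, these equations read $\sum_jc_{ij}(s_j-s_i)=0$, where
\[
c_{i0}=\rho e^{y_i^*},\qquad c_{i,m+1}=e^{-y_i^*},\qquad c_{ij}=\hbar^2U''(|y^*_i-y^*_j|).
\]
Multiply the last group of coefficients by a parameter running from $0$ to $1$. By the maximum principle there is always a unique solution, and it lies in $(0,1)^m$. It is strictly increasing in $i$ at the start. At a first coincidence $s_i=s_{i+1}$, subtraction would give
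\[
\sum_{j\ne i,i+1}(c_{i+1,j}-c_{ij})(s_j-s_i)=0 .
\]
Each term is nonnegative because $U''$ decreases, and the term $j=0$ is positive. So there is no coincidence.

For this $s$, the number $e^{-tG(s,y^*)}\operatorname{CT}e^{tG}$ is the return probability at time $t$ of a centred compound Poisson walk on $\mathbb Z^m$ with exponential moments. By the local limit theorem it is at least $ct^{-m/2}$. The integrand increases with each of the $m+1$ time gaps. Integrating over gaps of size at least $(t-1)(s_{i+1}-s_i)$ gives the reverse inequality. Since $\sum_i\partial_i\mathcal C(y^*)=0$, we conclude that
\[
E_m=\sum e^{-y_i^*}=\rho\sum e^{y_i^*}=\rho\,\partial_\rho\min\mathcal C .
\]

We next show that
\begin{equation}\label{TF}
\hbar\min\mathcal C\longrightarrow\min_{\nu\ge0,\ \int\nu=\mu}\int\Bigl((\rho e^y+e^{-y})\nu+\frac{\pi^2}6\nu^3\Bigr)dy .
\end{equation}
For the upper bound, approximate the minimizer by a step function with small gaps between the steps, place points with spacing $\hbar/\nu$, and use $U(y)\le y^{-2}$.

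For the lower bound, cut $\R$ into intervals of small length $\eta$. If one of them contains $n>k$ points, the $n-k$ distances between points $k$ apart sum to at most $k\eta$. Their inverse squares sum to at least $(n-k)^3/(k\eta)^2$. Summing over $k\le k_0$, the interval contributes at least $(1-\eps)\frac{\pi^2}6\eta\nu^3$ to the interaction in $\hbar\mathcal C$, where $\nu=\hbar(n-k_0)_+/\eta$. Subtract $\lambda\hbar m$, with $\lambda$ the multiplier of the limit problem, and minimize on each interval separately. Only finitely many intervals can contribute negatively. Letting $\hbar\to0$, then $\eta\to0$ and $k_0\to\infty$, proves \eqref{TF}.

After $y\mapsto-y$, the minimizer in \eqref{TF} is the function $\nu$ of \eqref{ME}. Hence $\rho\partial_\rho$ of the limit is $\int\rho e^{-y}\nu=\int e^y\nu=\E$. Both sides of \eqref{TF} are concave in $\rho$, so their derivatives converge. The argument applies along every sequence, which gives local uniformity.
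\end{proof}

\subsection{Matrix elements}

\begin{lemma}\label{slab}
Let $L$ be large, let $\rho$ and $\hbar L$ lie in compact subsets of $(0,\infty)$, and let $m\le2L$. The total volume of the slabs of flux $m$ with $k$ labelled incoming and $l$ labelled outgoing ends is at most
\[
e^{\tau E_m}L^{(k+l)/2}(CL/k)^{2k}(CL/l)^{2l}.
\]
\end{lemma}

\begin{proof}
Let $\bar\alpha$ be $\alpha$ with $p$ and $q$ exchanged. Let $w(\alpha)$ be the product of its weights, and put $\mathfrak z_\alpha=|\Aut\alpha|\,w(\alpha)$. The operator $H$ is symmetric for the pairing in which $p_k,q_k$ are adjoint to $k\partial_{q_k},k\partial_{p_k}$. Hence $K_\tau(\alpha,\beta)\mathfrak z_\beta=K_\tau(\bar\beta,\bar\alpha)\mathfrak z_\alpha$.

The operator $H$ contains $\sum k(q_k\partial_{p_k}+\rho p_k\partial_{q_k})$. So the coefficient of $\bar\beta$ in $H^l\beta$ is at least $l!\,c^l$, with $c=\min(1,\rho)$. A diagonal entry of the nonnegative matrix $H^ke^{\tau H}H^le^{\tau H}$ is at most its spectral radius. Therefore
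\[
K_\tau(\alpha,\beta)^2\,\frac{\mathfrak z_\beta}{\mathfrak z_\alpha}\,k!\,l!\,c^{k+l}\le e^{2\tau E_m}E_m^{k+l}.
\]
As $E_m\le CL$, we get $K_\tau(\alpha,\beta)|\Aut\beta|\le e^{\tau E_m}(CL)^{(k+l)/2}w(\alpha)^{1/2}$. Finally $w(\alpha)\le(2L/k)^k$, and there are at most $(CL/k)^k$ ways to give weights and marks to $k$ labelled ends.
\end{proof}

For the lower bound we need to know that slabs with a single edge at each end already have the full growth rate. We obtain them by refining slabs of bounded flux.

\begin{proposition}\label{single}
Fix $\tau>0$, and let $\hbar\to0$ and $\hbar m\to\mu>0$. Then $\hbar\log K_\tau(p_m,p_m)\to\tau\E(\mu,\rho)$. For a slab from $p_m$ to $p_m$ chosen according to volume, the number of floors $f$ and the genus $g$ satisfy, in probability,
\[
\hbar f\to\tau\rho\E_\rho,\qquad2\hbar g\to\tau(\mu\E_\mu-\E).
\]
\end{proposition}

\begin{proof}
We have $K_\tau(p_m,p_m)\le e^{\tau E_m}$. For the lower bound fix a small $\eps>0$, put $w_0=\lceil2/\eps\rceil$, and fix $B>1$ and $m_0>(w_0B)^2$. Let $N=\lfloor m/m_0\rfloor$ and $\hbar_0=N\hbar$. Consider slabs from $p_{m_0}$ to $p_{m_0}$ of length $N\tau$ with parameter $\hbar_0$. Since $\hbar_0\to\mu/m_0$, the Perron--Frobenius theorem shows that their volume $K\geq1$ satisfies $K\ge ce^{N\tau E_{m_0}(\rho,\hbar_0)}$.

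Let such a slab have $n$ marks, so that its genus is $g=n-f$. A \emph{chain} is a maximal path whose interior floors have valence two. Call a chain or an edge \emph{light} if its weight is at most $w_0$, and let $j$ be the number of light chains.

A real circulation on a graph can be rounded to an integral one, changing each value by less than one. Hence each of the $N^g$ classes of integral circulations modulo $N$ has a representative with values in $(-N,N)$. Circulations are constant on chains. Apply the pigeonhole principle to the values on the light chains, and subtract one representative from the others. We obtain at least $N^gw_0^{-j}$ pairwise incongruent circulations $\varphi$, bounded by $\eps N$ on light chains and by $2N$ everywhere. Thus $|\varphi_e|\le\eps Nw_e$. We choose them in terms of the graph and the set of light chains only.

Give the slab the weights $Nw+\varphi$, add $m-Nm_0$ along a fixed path through it, and divide the times by $N$. For a given set of light chains this construction is injective. The powers of $N$ from the weights, the times, the parameter $\hbar$ and the circulations cancel, since $2n-(n+f)-2g+g=0$. The sum of $\eps^j(1-\eps)^n$ over all possible sets of light chains is at most one. Therefore
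\begin{equation}\label{refine}
K_\tau(p_m,p_m)\ge K\cdot\mathbb E\bigl[(1-\eps)^{3n}(\eps/w_0)^j\bigr].
\end{equation}

Let $j'$ be the number of light edges that leave a floor with at least two outgoing edges. A light chain not starting in this way starts where at least two light chains end. So $j\le2j'$.

Multiply the volume by $2^nB^{j'}$. The ordered splittings of a weight at most $m_0$ into $k\ge2$ parts then have total weight at most
\[
(w_0B)^k+k(m_0+w_0B)^{k-1}\le(k+1)(2m_0)^{k-1}.
\]
The choices of incoming edges at a floor have total weight at most $e^{\hbar_0m_0}$. So the modified operator sends each monomial to a polynomial with coefficient sum at most $Cm_0$, where $C$ depends only on $\mu$ and $\rho$. Hence $\mathbb E[2^nB^{j'}]\le e^{C\tau m}$.

By Jensen's inequality, $\mathbb E\,n\le C\tau m$ and $\mathbb E\,j\le C\tau m/\log B$. Apply Jensen's inequality to \eqref{refine}. Then let $\hbar\to0$, $m_0\to\infty$, $B\to\infty$ and $\eps\to0$, in this order, and use Proposition \ref{eigen}. This proves the first assertion.

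The volume of a slab is proportional to $\rho^f\hbar^{2g}$. Replacing $(\rho,\hbar)$ by $(\rho e^\alpha,\hbar e^\beta)$ gives
\[
\hbar\log\mathbb E\,e^{\alpha f+2\beta g}\to\tau e^{-\beta}\E(\mu e^\beta,\rho e^\alpha)-\tau\E(\mu,\rho).
\]
The limit is differentiable at the origin, so Markov's inequality gives the second assertion.
\end{proof}

\section{Asymptotics for Gromov--Witten invariants}\label{s4}

\subsection{The upper bound}
The \emph{core} of a diagram without tree components is obtained by deleting the legs and then repeatedly deleting floors of valence one. Each floor $v$ of the core is the root of a tree. The excess $k_v$ of this tree is the outgoing minus the incoming weight of the core at $v$. So the volume of the diagrams with a given core is $\prod_ew_e^2\prod_v\rho_{k_v}(z_v)$.

The \emph{size} of a diagram is $C_0|\df|$, where $C_0\ge1$ bounds all $|r-l|$. It bounds the number of floors and the sum $\sum k_v^+=\sum k_v^-$. Let $\chi$ be the number of edges minus the number of floors.

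\begin{lemma}\label{core}
Let $0<A'<A$ and $\eps>0$. There are $w_0$ and $C$ such that the following holds for large $L$ and all $\chi\ge0$. The diagrams without tree components, of size at most $L$ and with the given $\chi$, have volume at most $(2\chi)!\,A'^{-2\chi}e^{CL}$. Those whose core has at most $L/w_0$ edges of weight at most $w_0$ have volume at most $(2\chi)!\,A'^{-2\chi}e^{\eps L}$.
\end{lemma}

\begin{proof}
Cut $[0,1]$ into $J$ equal blocks. Let $m_j\le L$ be the total weight of the core at time $j/J$, so $m_0=m_J=0$. Let $B_j$ be the sum of $k_v^+$ over block $j$, so $\sum B_j\le L$. A floor of the core is a \emph{source} if it has no incoming core edge, and a \emph{sink} if it has no outgoing one.

We fix a \emph{type}. It consists of the $m_j$ and $B_j$, the number of core edges crossing each time $j/J$, and the numbers of sources, of sinks and of edges at them in each block. There are $L^{O(J)}$ types. Let $n^*$ be the largest of these numbers of edges and floors. The weights crossing a given time, or leaving sources, or entering sinks, sum to at most $L$. So $n^*\le L$ always, and $n^*\le2L/w_0$ in the second case of the lemma.

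\emph{Step 1: reduction to slabs.} Let $\hbar L$ lie in a compact subset of $(0,\infty)$. Choose $\xi_j$ so that block $j$ times $\{\xi_j\}$ lies in a fixed compact subset of $\D$. Let $\bar\rho_j$ be the maximum of $\rho(z,\xi_j)$ on the block. We claim that the volume of the type satisfies
\begin{equation}\label{blocks}
\hbar^{2\chi}\Vol\le\Bigl(\frac{CL}{n^*}\Bigr)^{CJn^*}\exp\sum_j\Bigl(\frac1JE_{m_{j-1}+B_j}(\bar\rho_j,\hbar)-\xi_j(m_j-m_{j-1})\Bigr).
\end{equation}

Write $\hbar^{2\chi}=\prod\hbar^{\mathrm{val}(v)-2}$. In block $j$ insert the factor $1=e^{-\xi_j(m_j-m_{j-1})}\prod e^{\xi_jk_v}$. Label the crossing edges, the sources, the sinks and the edges at them, and divide by the number of labellings. Delete the sources and sinks, and prolong their edges to the left and right ends of the block respectively. Every remaining floor now lies on a directed path through its block.

If $k_v>0$, add $k_v$ along a path from the left end to $v$. If $k_v<0$, add $|k_v|$ along a path from $v$ to the right end. Choose the paths in terms of the labelled graph only. The result is a slab of flux $m_{j-1}+B_j$. For a fixed graph and fixed $(k_v)$, this map on weights is a translation, so it is injective, and it decreases no weight. Summing over $k_v$ gives a factor $\rho(z_v,\xi_j)\le\bar\rho_j$. We may therefore apply Lemma \ref{slab} to each block.

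It remains to absorb the factor $L^{1/2}$ of each end. If $k$ edges cross a time $j/J$, they give $L^k/k!$. Suppose that a block has $p$ sinks with $n$ edges in total. The weights of these edges have product at most $(L/n)^n$. Together with their ends, the sinks therefore give at most
\[
\Bigl(\frac Ln\Bigr)^n\frac1{p!}\Bigl(C\sum_{i\ge2}\frac{\hbar^{i-2}L^{i/2}}{i!}\Bigr)^p\le\Bigl(\frac Ln\Bigr)^n\Bigl(\frac{CL}p\Bigr)^p .
\]
Sources are treated in the same way. This proves \eqref{blocks}.

\emph{Step 2: the choice of $\hbar$ and $\xi_j$.} By Lemma \ref{period}(2), the set
\[
R=\{(A-A')/2\le\Omega\le(A+A')/2\}
\]
is compact in $\D$. Put $\mu(z)=\hbar m_{j-1}$ on block $j$. Starting at the top point of $R$ over $z=0$, solve
\[
\dot\xi=-\max\bigl\{\E_\mu(\mu,\rho),\ \E(M,\rho)/M\bigr\},
\]
where the second entry means $\sqrt\rho$ if $M=0$. The right side is locally Lipschitz in $\xi$. Along the solution $\dot\Omega=\E(M,\rho)+M\dot\xi$. Convexity of $\E$ gives, in either case of the maximum,
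\begin{equation}\label{calib}
\E(\mu,\rho)+\mu\dot\xi\le\dot\Omega\le0 .
\end{equation}
Moreover $\dot\Omega\ge-C\mu$ in $R$ for $\mu\le1$, because $\E(M,\rho)/M\ge\sqrt\rho=\E_\mu(0,\rho)$. So for $\hbar\le c/L$ the solution stays in $R$ and $\Omega$ drops by less than $A'$.

Fix $\Lambda>\max(c,4A/\eps)$. Increase $\hbar$ until the total drop of $\Omega$ equals $A'$, or until $\hbar=\Lambda/L$. Put $\xi_j=\xi(j/J)$. Summation by parts gives
\[
-\sum_j\xi_j(m_j-m_{j-1})=\hbar^{-1}\int_0^1\mu\dot\xi\,dz .
\]
The functions $\mu$ and $\dot\xi$ are bounded independently of $J$, and $\sum\hbar B_j\le\Lambda$. By Proposition \ref{eigen} and \eqref{calib}, the exponent in \eqref{blocks} is at most
\[
\hbar^{-1}\int_0^1\dot\Omega\,dz+CL/J+o(L).
\]
In both cases the first term is at most $-A'/\hbar+\eps L/4$. Finally $\hbar^{-2\chi}e^{-A'/\hbar}\le(2\chi)!\,A'^{-2\chi}$. Choose $J$ large, and then $w_0$ large.
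\end{proof}

\begin{proposition}\label{upper}
As $|\df|+g\to\infty$, we have $V_{g,\df}\,x^\df\le(2g)!\,A(x)^{-2g}e^{o(|\df|+g)}$.
\end{proposition}

\begin{proof}
We may assume $g\ge1$. Take $A',\eps,w_0$ as in Lemma \ref{core}, put $L=2(C_0|\df|+g)$, and fix a small $\sigma>0$. Let $Y(\chi,L')$ be the volume of the diagrams without tree components, of size at most $L'$, whose core lies in $[\sigma,1-\sigma]$. Compressing time gives
\[
(1-2\sigma)^{|\df|+g}\,V_{g,\df}x^\df\le Y(g-1,L/2).
\]

Take a core edge of weight $w\le w_0$ from $v$ to $v'$. Delete it. Attach to $v$ an outgoing path of $w$ $(-1)$-floors after time $1-\sigma$, and to $v'$ an incoming path of $w$ $1$-floors before time $\sigma$. The size grows by at most a constant $C_1$, and the volume decreases by at most a constant factor. The operation can be undone once two floors are specified.

If the component of the edge has genus at least two, then $\chi$ drops by one and no tree component appears. If it has genus one, it becomes a tree with two specified floors. Such trees have finite total volume, since $x\in\U$, and removing this component restores $\chi$.

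Let $Y^*(\chi)$ be the second bound of Lemma \ref{core}. Counting diagrams with a chosen core edge of weight at most $w_0$ gives, for $L'+C_1\le L$,
\[
\frac L{w_0}\bigl(Y(\chi,L')-Y^*(\chi)\bigr)\le CL^2\,Y(\chi-1,L'+C_1)+C\,Y(\chi,L').
\]
Thus $Y(\chi,L')\le2Y^*(\chi)+CL\,Y(\chi-1,L'+C_1)$ for large $L$, with $Y=0$ for $\chi<0$.

Iterate $p=\lfloor L/2C_1\rfloor$ times and apply the first bound of Lemma \ref{core} to the remainder. Since $(2\chi-2i)!\le(2\chi)!/(2i)!$, we obtain
\[
Y(\chi,L/2)\le(2\chi)!\,A'^{-2\chi}\Bigl(2e^{\eps L}\sum_{i\ge0}\frac{(CL)^i}{(2i)!}+e^{CL}\frac{(CL)^p}{(2p)!}\Bigr).
\]
The sum is $e^{O(\sqrt L)}$ and the last term tends to zero. Let $A'\to A$ and $\eps,\sigma\to0$.
\end{proof}

Applying this at a point slightly larger than $x$ shows that $F_g(x)$ converges. It also shows that, for any $C'$, there is $C$ such that for large $g$
\begin{equation}\label{tail}
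\sum_{|\df|>Cg}(|\df|+g)^2\,V_{g,\df}x^\df\le(2g)!\,e^{-C'g}.
\end{equation}

\subsection{The lower bound}

\begin{theorem}\label{potential}
For $x\in\U$ we have $F_g(x)=(2g)!\,A(x)^{-2g}e^{o(g)}$.
\end{theorem}

\begin{proof}
The upper bound follows from Proposition \ref{upper} and \eqref{tail}. For the lower bound, take the trajectory of Proposition \ref{path}. Cut an interval $[z',z'']\subset(z_0,z_1)$ into $J$ blocks of length $\tau$. Let $\xi_j$ be the value of $\xi^*$ at the start of block $j$, and let $\underline\rho_j$ be the minimum of $\rho(z,\xi_j)$ on the block. We let $\hbar\to0$ first. We construct pieces that start with one unmarked edge of weight $m_{j-1}$ and end with one of weight $m_j$, beginning with $m_0=\lfloor\mu(z')/\hbar\rfloor$.

In block $j$ put $m=m_{j-1}-\lceil C_2\tau/\hbar\rceil$, and choose a slab from $p_m$ to $p_m$ with parameter $\underline\rho_j$ according to volume. At each floor $v$ attach an independent rooted tree, with law $e^{k_v\xi_j}\Vol/\rho(z_v,\xi_j)$. The excess $k_v$ has mean $\rho_\xi/\rho$ and bounded variance. By Proposition \ref{single} and Chebyshev's inequality, for a suitable constant $C_2$ the following hold with probability tending to one:
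\[
\hbar\sum k_v^-\le C_2\tau,\qquad\hbar\sum k_v=\tau\E_\rho\rho_\xi+O(\tau^2),\qquad2\hbar g_j=\tau(\mu\E_\mu-\E)+O(\tau^2).
\]
Here $g_j$ is the genus of the slab, and the right sides are evaluated at the start of the block with $\mu=\hbar m_{j-1}$. At a cost polynomial in $1/\hbar$ we fix the values of $g_j$ and of $m_j=m_{j-1}+\sum k_v$.

If $k_v>0$, add $k_v$ along a path from $v$ to the outgoing end. If $k_v<0$, add $|k_v|$ along a path from the incoming end to $v$. Then add $m_{j-1}-m-\sum k_v^-\ge0$ along a path through the slab. As before, this is injective and decreases no weight. The resulting pieces satisfy
\[
\hbar\log\bigl(\hbar^{2g_j}\Vol\bigr)\ge\tau\E-\hbar\,\xi_j(m_j-m_{j-1})-O(\tau^2).
\]
The numbers $\hbar m_j$ follow Euler's scheme for $\dot\mu=\E_\rho\rho_\xi$, so they stay within $O(\tau)$ of $\mu$.

Concatenate the pieces. Close them on the left by a tree of excess $m_0$ rooted before $z'$, and on the right by a branch of weight $m_J$. By Lemma \ref{domain}(1), these have volumes at least $e^{-m_0\xi_+(z_0)-o(1/\hbar)}$ and $e^{m_J\xi_-(z_1)-o(1/\hbar)}$. We obtain connected diagrams of genus $g'=\sum g_j$. The pieces can be recovered once the two closing edges are specified. After an integration by parts, $\hbar\log(\hbar^{2g'}\Vol)$ is at least
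\[
\int_{z'}^{z''}(\E+\mu\dot\xi^*)\,dz-\mu(z')\bigl(\xi_+(z_0)-\xi^*(z')\bigr)-\mu(z'')\bigl(\xi^*(z'')-\xi_-(z_1)\bigr)-O(\tau).
\]
By Proposition \ref{path}, for each $\eps>0$ and all small $\hbar$ there is therefore a genus $g'$ with
\[
|2\hbar g'-S|\le\eps,\qquad\sum_\df(|\df|+g')^2\,V_{g',\df}x^\df\ge\hbar^{-2g'}e^{-(S+\eps)/\hbar}.
\]

Given a large $g$, take $\hbar=(S+2\eps)/2g$. Then $0<g-g'\le C\eps g$. Since $S\le A$, Stirling's formula and \eqref{tail} give a degree with $|\df|\le Cg$ and
\[
V_{g',\df}x^\df\ge(2g')!\,A^{-2g'}e^{-C\eps g}.
\]
Use Lemma \ref{glue}(2) to glue on the diagrams of Lemma \ref{glue}(3) with $p=1$ and $h=g-g'$. The genus becomes $g$, and the loss relative to $(2g)!\,A^{-2g}$ is $e^{O(\eps\log(1/\eps))g}$. Let $\eps\to0$.
\end{proof}

\subsection{Curve counts}

\begin{theorem}\label{counts}
Under the hypotheses of Theorem \ref{i2}, $\frac1n\log\bigl(V_{g,\df}/(2g)!\bigr)\to\Phi(\vartheta,\de)$, and this number is finite.
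\end{theorem}

\begin{proof}
The upper bound is Proposition \ref{upper}. Let $\mathcal T=\log\U$. This set is convex and stable under decreasing the coordinates. We work modulo the vectors orthogonal to all degrees, and write $\mathbf 1=(1,\dots,1)$.

\emph{Genus zero.} Take $\eps$ and $c$ as in Lemma \ref{glue}(2). Let $h(\de)$ be the supremum of
\[
\sum_i\alpha_i\log\bigl(ce^{-\eps|\df_i|}V_{0,\df_i}\bigr)
\]
over the finite decompositions $\de=\sum\alpha_i(\df_i+\ef)$ with $\alpha_i>0$. The function $h$ is concave and homogeneous. It is finite at vectors with positive entries, by Lemma \ref{glue}(1) and because $\U\neq\varnothing$.

Let $-\tf$ be a supporting linear function at $\de$. Then $V_{0,\df}\,e^{\df\cdot(\tf-\eps\mathbf 1)}$ is bounded, so $\tf-2\eps\mathbf 1\in\mathcal T$. Hence $h(\de)\ge\Phi(0,\de)-2\eps|\de|$.

After a small perturbation, we may assume that in a nearly optimal decomposition the $\df_i+\ef$ generate the lattice spanned by all degrees. If $\df/n\to\de$, we can then write $\df+\ef=\sum p_i(\df_i+\ef)$ with $p_i/n\to\alpha_i$. Lemma \ref{glue}(2) gives the lower bound for $g=0$. Gluing on the diagrams of Lemma \ref{glue}(3) gives it for $\vartheta=0$.

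\emph{The case $\vartheta>0$.} By Theorem \ref{potential}, the function
\[
\phi(\tf)=-2\log A(e^\tf)=\lim_g\tfrac1g\log\bigl(F_g(e^\tf)/(2g)!\bigr)
\]
is convex and nondecreasing on $\mathcal T$. At each point it is touched from above by a $C^1$ function $-2\log P(\lambda,e^\tf)$. So it is differentiable. Markov's inequality now shows that $\df/g\to\nabla\phi(\tf)$ in probability for the weights $V_{g,\df}e^{\df\cdot\tf}$. Hence there are degrees $\df_g=g\nabla\phi(\tf)+o(g)$ with
\begin{equation}\label{exposed}
\log\bigl(V_{g,\df_g}/(2g)!\bigr)=g\bigl(\phi(\tf)-\tf\cdot\nabla\phi(\tf)\bigr)+o(g).
\end{equation}

By Lemma \ref{glue}(1), $\df\cdot\tf$ is bounded above on $\mathcal T$ for each $\df$ with positive entries. By Lemma \ref{glue}(3), $\phi(\tf)\ge\ef'\cdot\tf/p-C_p$ for every $p$. Taking $p$ large shows that $\vartheta\phi(\tf)-(1-\eps)\de\cdot\tf$ is bounded below and tends to infinity with $\tf$. In particular $\Phi$ is finite.

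Let $\tf$ minimize this function on the closed set $\overline{\mathcal T}-\eps\mathbf 1\subset\mathcal T$. The vector $\de'=(1-\eps)\de-\vartheta\nabla\phi(\tf)$ lies in the normal cone of that set at $\tf$. Therefore
\[
0\le\de'\le\de,\qquad\Phi(0,\de')=-\de'\cdot\tf-\eps|\de'|.
\]
Glue the diagrams in \eqref{exposed} to rational diagrams of degree $\df-\df_g-\ef=n(\de'+\eps\de)+o(n)$. By the genus zero case and the superadditivity of $\Phi(0,\cdot)$, the lower limit in the theorem is at least
\[
\vartheta(\phi-\tf\cdot\nabla\phi)+\Phi(0,\de')+\eps\Phi(0,\de)\ \ge\ \Phi\bigl(\vartheta,(1-\eps)\de\bigr)-O(\eps).
\]
The concave function $\Phi(\vartheta,\cdot)$ is continuous at $\de$. Let $\eps\to0$.
\end{proof}

Let $N_{g,\df}(m)$ be the connected logarithmic invariant of genus $g+m$ with simple free contacts, $|\df|+g-1$ point insertions and the class $(-1)^m\lambda_m$, normalized as in \cite{DN}.

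\begin{corollary}\label{lambda}
For fixed $m\ge0$, Theorem \ref{i2} holds with $(-1)^mN_{g,\df}(m)$ in place of $N_{g,\df}$.
\end{corollary}

\begin{proof}
Put $\mathsf s(u)=2\sin(u/2)/u$. Bousseau's correspondence \cite{Bo}, in the floor diagram form of \cite[Section 2]{DN}, states that $\sum_mN_{g,\df}(m)u^{2m}$ is the sum of
\[
\mathsf s(u)^{\#\mathrm{legs}}\prod_ew_e^2\,\mathsf s(w_eu)^2
\]
over the connected marked floor diagrams. The coefficient of $(-u^2)^k$ in $\mathsf s$ is positive. So $(-1)^mN_{g,\df}(m)/N_{g,\df}$ lies between a positive constant and a polynomial in $|\df|+g$.
\end{proof}

\subsection{The projective plane}
For $\mathbb P^2$ we may take $\Pi=xe^\xi$, $x_b=1$ and $x_t=0$. Replace the time interval $[0,1]$ in \eqref{trees} by $[0,T]$. The new functions $\rho$ and $a$ are $T^{-2}\rho$ and $T^{-1}a$, evaluated at $(z/T,\xi-\log T)$ with parameter $xT^3$. Define
\[
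I(s;x,T)=\int_{(T,-\infty)}^{(0,\infty)}\int_\R e^{-sW}(d\xi+e^y\,dz)\,dy .
\]
By \eqref{closed}, this is independent of the path.

\begin{theorem}\label{plane}
The function $I$ has the properties stated in Theorem \ref{i3}.
\end{theorem}

\begin{proof}
The formula for the Laplace transform follows from \eqref{omega}. Equation \eqref{qde} determines the Taylor series in $T$, which gives uniqueness. Analyticity for $T>0$ follows from Lemma \ref{domain}(3) and the rapid decay at the ends of the path.

A tree of excess $k$ has at least $k$ floors. The scaling above then shows that $\xi_\pm\to\pm\infty$ uniformly as $T\to0$. So for small $T$ we may use the path consisting of the two half-slices and the segment $\xi=0$. Along it $b$ is uniformly small, also for complex $T$. Hence $I$ is analytic at $T=0$, and it suffices to prove \eqref{qde} for formal series in $T$.

Order by order, the path can be moved to $z=0$. So $I=\iint_{\R^2}e^{-sW}d\xi\,dy$, where $W=W(0,\xi,y)$ has Laurent polynomial coefficients. With $X=e^y$, $Y=e^{-\xi}$ and $Z=x/XY$, equations \eqref{trees} give
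\[
W=W_0+TYZ+O(T^2),\qquad W_0=X+Y+Z .
\]

Put $\nabla_1=-\theta/s$, $\nabla_2=-\partial_T/s$ and $I_0=I|_{T=0}$. For $i,j,k\ge0$, Mellin inversion gives
\begin{equation}\label{mellin}
\iint X^iY^jZ^ke^{-sW_0}=\frac{s^{-i-j-k}}{2\pi\sqrt{-1}}\int\Gamma(p+i)\Gamma(p+j)\Gamma(p+k)(xs^3)^{-p}\,dp .
\end{equation}
In particular $\nabla_1^3I_0=xI_0$. All the integrals \eqref{mellin} lie in the span of $I_0,\nabla_1I_0,\nabla_1^2I_0$ over $\C[x^{\pm1},s^{-1}]$.

Let $\ell_j=\operatorname{Res}_{p=0}p^j\Gamma(p)^3(xs^3)^{-p}$, a polynomial of degree $2-j$ in $\log(xs^3)$, with $\ell_2=1$. Taking residues, each integral $f$ in \eqref{mellin} is uniquely $\sum_{j=0}^2J_j\,s^{-j}\ell_j$ with $J_j$ Laurent series in $s$. The series $J_0$ is the constant term in $X,Y$ of the integrand. Put $J(f)=\sum J_j\mathsf h^j$, where $\mathsf h^3=0$. Then
\[
J(\nabla_1f)=(\mathsf h+\nabla_1)J(f),\qquad J(I_0)=1+O(s^3).
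\]
So $J(\nabla_1^jI_0)=\mathsf h^j+O(s)$ for $j\le2$, and these three functions are independent. The series
\[
e_0=I,\qquad e_1=\nabla_1I,\qquad e_2=\nabla_2I
\]
reduce to them at $T=0$. Therefore $\nabla_ie_j=\sum_kc_{ij}^ke_k$ with $c_{ij}^k\in\C[x^{\pm1},s^{\pm1}][[T]]$. We show that these coefficients do not depend on $s$.

\emph{Regularity at $s=\infty$.} The elements $1,Z,YZ$ span the Jacobian ring of $W_0$. So every series $\psi$ in $T$ with Laurent polynomial coefficients, independent of $s$, can be written as
\[
\psi=c_0+c_1\theta W+c_2\partial_TW+\psi_1W_\xi+\psi_2\partial_yW,\qquad c_k\in\C[x^{\pm1}][[T]].
\]
Integration by parts gives
\[
\iint\psi e^{-sW}=\sum c_ke_k+s^{-1}\iint(\partial_\xi\psi_1+\partial_y\psi_2)e^{-sW}.
\]
Modulo a fixed power of $T$, the coordinates of all such integrals have bounded degree in $s$. The largest degree $N$ satisfies $N\le\max(0,N-1)$, so $N\le0$. Each $\nabla_ie_j$ is such an integral plus $s^{-1}$ times another.

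\emph{Regularity at $s=0$.} Use the path through $\xi=0$, and estimate each coefficient in $T$ as $s\to0^+$. On the middle segment $\int e^{y-sW}dy=1/s+O(1)$. On the half-slices $\int e^{-sW}dy=2e^{-sa}\mathsf K_0(2s\sqrt\rho)$, where $\mathsf K_0$ is the Bessel function. Its derivatives of positive order in $(a,\log\rho)$ are $O(1+|\xi|)$, uniformly in $s\le1$. The corrections to $a$ and $\log\rho$ there are $O(e^{-|\xi|})$. Hence
\[
I=I_0-T/s+O(1).
\]
Also $W$ has no constant term, so $J_0(I)=1+O(s^2)$. Together these give $J(I)=1-sT\mathsf h^2+O(s^2)$. Thus $J(e_j)=\mathsf h^j+O(s)$, and each $J(\nabla_ie_j)$ is regular at $s=0$. So are the $c_{ij}^k$.

The matrices $C_i=(c_{ij}^k)$ are therefore independent of $s$. The identity $[\nabla_1,\nabla_2]=0$ gives
\[
[C_1,C_2]=0,\qquad\partial_TC_1=\theta C_2 .
\]
Moreover $C_ie_0=e_i$, and at $T=0$ the matrix $C_1$ is small quantum multiplication by the hyperplane class $\mathsf h$. Since $e_0$ is cyclic for $C_1$, the matrix $C_1$ modulo $T^n$ determines $C_2$ modulo $T^n$, and hence $C_1$ modulo $T^{n+1}$.

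Big quantum multiplication by $\mathsf h$ and $\mathsf h^2$ satisfies the same conditions. So it agrees with $C_1$ and $C_2$. The relation
\[
\mathsf h\star\mathsf h=\mathsf h^2+(\theta^3F)\,\mathsf h+\theta^2\partial_TF
\]
now gives \eqref{qde}.
\end{proof}

\end{document}
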